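\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fpb}{\bar{\mathfrak{p}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\PR}{\mathrm{PR}}
\newcommand{\MSD}{\mathrm{MSD}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
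\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The two-variable main conjectures for elliptic curves at split good ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime of good ordinary reduction for an elliptic curve $E/\Q$, and let $K$ be an imaginary quadratic field in which $p$ splits and by which $E$ does not have complex multiplication. We prove the ordinary and the Greenberg main conjectures for $E$ over the $\Z_p^2$-extension of $K$, as integral equalities. No Heegner hypothesis and no hypothesis on $E[p]$ is needed; in particular $E[p]$ may be reducible. For $p\geq5$ the bad primes of $E$ may behave arbitrarily in $K$, and for $p=3$ we ask that they be unramified.
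\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$ with good ordinary reduction at an odd prime $p$. Let $K$ be an imaginary quadratic field of discriminant $D_K<0$ in which $p=\fp\fpb$ splits. We fix embeddings of $\overline\Q$ in $\mathbb{C}$ and in $\overline\Q_p$, the second one inducing $\fp$. Write $K_\infty$ for the $\Z_p^2$-extension of $K$, and put
\[
\Gamma_K=\Gal(K_\infty/K),\qquad \Lambda=\Z_p[[\Gamma_K]],\qquad \Lambda^{\ur}=\Lambda\widehat\otimes W(\overline\F_p).
\]
There are two dual Selmer groups of $E$ over $K_\infty$, and each comes with a $p$-adic $L$-function:
\begin{enumerate}
\item $\CX_\ord(E/K_\infty)$ is defined by the ordinary condition at $\fp$ and $\fpb$. It corresponds to Perrin-Riou's function $\CL_p^{\PR}(E/K)$, whose range of interpolation consists of the characters of finite order.
\item $\CX_\Gr(E/K_\infty)$ is defined by the relaxed condition at $\fp$ and the strict condition at $\fpb$. It corresponds to Greenberg's function $\CL_p^{\Gr}(E/K)$, whose range of interpolation consists of characters of infinite order.
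\end{enumerate}
The definitions are recalled in Sections \ref{sec:sel} and \ref{sec:L}. We follow the conventions of Yan--Zhu \cite{YZ}.

\begin{conj}\label{conj}
Both modules are $\Lambda$-torsion, and
\begin{enumerate}
\item $\Char_\Lambda\CX_\ord(E/K_\infty)=(\CL_p^{\PR}(E/K))$;
\item $\Char_\Lambda\CX_\Gr(E/K_\infty)\,\Lambda^\ur=(\CL_p^{\Gr}(E/K))$.
\end{enumerate}
\end{conj}

When $E[p]$ is irreducible over $G_K$ and $(N,D_K)=1$, this is \cite[Conjecture 1.1]{YZ}; the coprimality is a standing assumption of that paper.

\subsection{Main result}

\begin{thm}\label{main}
Suppose that $E$ does not have complex multiplication by $K$. If $p=3$, suppose also that $(N,D_K)=1$. Then Conjecture \ref{conj} holds.
\end{thm}

If $E$ has complex multiplication by $K$, then $E[p]$ is reducible over $G_K$. So the theorem proves \cite[Conjecture 1.1]{YZ} in full. It also extends that conjecture to residually reducible primes and, for $p\ge5$, to fields ramified at bad primes of $E$.

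Skinner--Urban \cite{SU} proved part (1) for curves with large Galois image when the inert part of $N$ is a square-free product of an odd number of primes, at each of which $E[p]$ ramifies. Castella--Wan \cite{CW} treated certain semistable curves of root number $-1$ over $K$. Under the Heegner hypothesis, that every prime dividing $N$ splits in $K$, Burungale--Castella--Skinner \cite[Theorem 1.4.1]{BCS} proved part (1) for $p>3$ when the mod $p$ representation is surjective and has no vexing primes. The closest result to ours is \cite[Theorem 1.2]{YZ}. It assumes the Heegner hypothesis and the absolute irreducibility of $E[p]$ over $G_K$. It gives the inclusions $\subset$ in Conjecture \ref{conj}, and it gives equality if $T_pE/(\sigma-1)T_pE\simeq\Z_p$ for some $\sigma\in G_{\Q(\mu_{p^\infty})}$.

This last condition was recently removed from the cyclotomic main conjecture by Fan--Wan and by Xu, building on a method of \cite{OAI}; see \cite[Theorem C and \S1.7]{Xu}. Their result turns the inclusions of \cite{YZ} into equalities for $p\geq5$, but the Heegner and irreducibility hypotheses remain. None of the two-variable results just listed allows a prime of additive reduction to be inert in $K$, or $E[p]$ to be reducible. The usefulness of an Euler system divisibility over $\Lambda$ was pointed out in \cite[\S1.5]{BCS}, and an Euler system over $K$ has since been constructed by Burungale--Sangiovanni Vincentelli \cite{BSV}. We do not use it. We obtain the divisibility, at every height one prime, from the Beilinson--Flach classes over $\Q$.

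\begin{remark}
Two cases are left out. If $E$ has complex multiplication by $K$, the conjecture concerns a pair of Hecke characters, which is the subject of Rubin's work \cite{Rub91}. For $p=3$, the condition $(N,D_K)=1$ serves only to keep us in the setting in which the reciprocity laws are used at that prime in \cite{BSTW,CGS,YZ}. We also point out that at Eisenstein primes we use the cyclotomic main conjecture of \cite{CGS}, whose anomalous case is proved in the preprint \cite{KY}.
\end{remark}

The theorem gives the rank zero case of the Bloch--Kato conjecture, and its converse, for all twists of finite order in the tower.

\begin{cor}\label{twists}
Under the hypotheses of Theorem \ref{main}, let $\xi$ be a character of $\Gamma_K$ of finite order. Then $L(E/K,\xi,1)\neq0$ if and only if $H^1_f(K,V_pE\otimes\xi)=0$.
\end{cor}

It also gives the integral anticyclotomic main conjecture for the Bertolini--Darmon--Prasanna function with no hypothesis on $E[p]$ (Corollary \ref{bdp}).

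\subsection{Strategy}
The main step is the inclusion
\begin{equation}\label{upper}
\CL_p^{\PR}(E/K)\in\Char_\Lambda\CX_\ord(E/K_\infty),
\end{equation}
which is opposite to the one in \cite{YZ}. We check it at each height one prime $P$ of $\Lambda$. We deform the Selmer complex by tame characters, and choose these so that the linear part of the differential is sufficiently general. The Beilinson--Flach classes deform along with the complex, and unique factorization gives the bound.

The use of tame deformations, Bockstein maps and commutators in place of Kolyvagin derivatives comes from \cite{OAI} and the work of Fan--Wan and Xu, who treat the prime $(p)$ of the cyclotomic Iwasawa algebra \cite{Xu}. Our setting has three further features. The prime $P$ is arbitrary, so the representation modulo $P$ may be self-dual and may have cohomology at the bad primes. The lattice in which the classes lie need not be induced from $K$. Finally, its ordinary line need not be saturated in the induced lattice. We handle the last two points by deforming two Selmer complexes at once. When $P=(p)$ and $E[p]$ is reducible over $G_K$, we use instead the vanishing of the split prime $\mu$-invariant.

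Given \eqref{upper}, it is enough to prove equality on the cyclotomic line, as in \cite[Lemma 3.2]{SU}. For irreducible $E[p]$ we do this by comparing four quadratic twists of $E$, applying \cite{YZ} over two Heegner fields and \eqref{upper} over a third field. For part (2), we show that its failure is measured by a factor independent of $E$. We then evaluate this factor on one curve covered by \cite{BSTW}.

\section{Selmer groups}\label{sec:sel}

From now on $E$, $K$ and $p$ satisfy the hypotheses of Theorem \ref{main}. Let $\epsilon_K$ be the quadratic character of $K$, let $E^K$ be the corresponding twist, and let $\tau$ be complex conjugation. Frobenius elements are arithmetic. Write $\Gamma_K=\Gamma^+\times\Gamma^-$ for the decomposition under $\tau$, with generators $\gamma^\pm$. Put $I=(\gamma^--1)$, so that $\Lambda/I$ is the Iwasawa algebra $\Lambda_\Q$ of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$.

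Let $T=T_pE$, with its ordinary filtration $0\to T^+\to T\to T^-\to0$, where $T^-$ is unramified. Since $E$ does not have complex multiplication by $K$, the representation $V_pE$ is absolutely irreducible over $G_K$. Let $\varepsilon:G_K\to\Lambda^\times$ be the tautological character, and put
\[
\bT=T\otimes\Lambda(\varepsilon),\qquad\bT^\pm=T^\pm\otimes\Lambda(\varepsilon),\qquad\TT=\Ind_K^\Q\bT .
\]
Let $S$ be the set of primes dividing $pND_K$. We write $G_S$ and $G_{K,S}$ for the Galois groups over $\Q$ and $K$ of the maximal extension unramified outside $S\cup\{\infty\}$. We write $Sm$ for $S$ together with the primes dividing $m$.

\subsection{Selmer complexes}
Consider the classes in $H^1(G_{K,S},\bT^\vee(1))$ which are trivial at the places over $S\setminus\{p\}$; here $\bT^\vee(1)=T\otimes\Lambda^\vee$. Then $\CX_\ord=\CX_\ord(E/K_\infty)$ is the Pontryagin dual of the group of such classes coming from $H^1(K_v,T^+\otimes\Lambda^\vee)$ at both $v\mid p$. Likewise $\CX_\Gr$ is the dual of the group of such classes trivial at $\fpb$. The $\Lambda_\Q$-module $\CX_\ord(E/\Q_\infty)$ is defined in the same way.

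As a $G_{\Q_p}$-module, $\TT=\bT_\fp\oplus\bT_{\fpb}$. Put
\[
\TT_0^+=\bT^+_\fp\oplus\bT^+_{\fpb},\qquad\TT_1^+=\bT^+_\fp\oplus\bT_{\fpb},\qquad\TT_\Gr^+=\bT_{\fpb}.
\]
For $\nu\in\{0,1,\Gr\}$ define, with continuous cochains,
\[
C_\nu=\Cone\Big(C^\bullet(G_S,\TT)\oplus\bigoplus_{q\in S}U_q\longrightarrow\bigoplus_{q\in S}C^\bullet(G_{\Q_q},\TT)\Big)[-1],
\]
where $U_p=C^\bullet(G_{\Q_p},\TT_\nu^+)$ and $U_q=C^\bullet(G_{\Q_q}/I_q,\TT^{I_q})$ for $q\ne p$. A cochain is a triple $(a,a^+,\alpha)$, and its differential is $(da,\,da^+,\,\mathrm{res}\,a-a^+-d\alpha)$. Let $C'_\nu$ be the same complex for $\Hom_\Lambda(\TT,\Lambda(1))$ and the annihilator of $\TT_\nu^+$.

For $q\neq p$ we have
\begin{equation}\label{inertia}
\TT|_{I_q}\simeq\big(T\oplus(T\otimes\epsilon_K)\big)\otimes_{\Z_p}\Lambda ,
\end{equation}
so $\TT^{I_q}$ is a free direct summand. Hence these complexes are perfect, and their formation commutes with passage to quotients of $\Lambda$; see \cite[Chapters 3, 4 and 6]{Nek}. Tensor products of complexes are always derived. There are exact triangles
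\begin{equation}\label{triangles}
C_0\to C_1\xrightarrow{\loc^-}\RG(K_{\fpb},\bT^-),\qquad C_\Gr\to C_1\xrightarrow{\loc^+}\RG(K_\fp,\bT^+).
\end{equation}

No prime splits completely in $\Q_\infty$. Therefore the local $H^0$ of $\bT$ and $\bT^\pm$ vanish, and all local classes away from $p$ are unramified \cite[Appendix B.3]{Rub00}. It follows that
\begin{equation}\label{H1}
H^1(C_1)=\ker\big(H^1(G_{K,S},\bT)\to H^1(K_\fp,\bT^-)\big).
\end{equation}
Poitou--Tate duality gives exact sequences
\begin{equation}\label{PT}
0\to\CX_\ord\to H^2(C_0)\to H^2(\Q_p,\TT_0^+),\qquad 0\to\CX_\Gr\to H^2(C_\Gr)\to H^2(\Q_p,\TT_\Gr^+).
\end{equation}
It also shows that $H^3(C_\nu)$ is a quotient of the coinvariants $\bT(-1)_{G_K}$.

\begin{lem}\label{basic}
Let $P$ be a height one prime of $\Lambda$ and $k=\Frac(\Lambda/P)$. Put $k_0=\F_p$ if $P=(p)$, and $k_0=\Q_p$ otherwise.
\begin{enumerate}
\item Every open subgroup of $\Gamma_K$ has an element whose image in $k$ is transcendental over $k_0$.
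\item For $v\mid p$ we have $\RG(K_v,\bT^\pm)_P\simeq\Lambda_P[-1]$. Moreover $\CX_{\ord,P}=H^2(C_0)_P$ and $\CX_{\Gr,P}=H^2(C_\Gr)_P$.
\item $C_\nu\otimes k$ has cohomology only in degrees $1$ and $2$. Put $h_\nu=\dim H^2(C_\nu\otimes k)$. Then $H^1(C'_\nu\otimes k)$ has dimension $h_\nu$, while $H^1(C_\nu\otimes k)$ has dimension $h_\nu+1$ if $\nu=1$ and $h_\nu$ otherwise. Both of these $H^1$ inject into the cohomology of $G_S$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gamma^+$ and $\gamma^-$ were both algebraic, $\Lambda/P$ would be finite over $\Z_p$ by Weierstrass preparation. But $\Lambda/P$ has dimension two. This proves (1).

The decomposition groups at $\fp$ and $\fpb$ are open in $\Gamma_K$. By (1) and local duality, $\RG(K_v,\bT^\pm)\otimes k$ has no $H^0$ or $H^2$. The local Euler characteristic formula and \eqref{PT} now give (2).

By (1) again, $C_\nu\otimes k$ has no $H^0$ or $H^3$. Its Euler characteristic is $2-\operatorname{rank}\TT_\nu^+$. Let $q\in S\setminus\{p\}$. If $P\ne(p)$, then \eqref{inertia} shows that $U_q\otimes k$ is the unramified condition for $\TT\otimes k$, and that it is the exact orthogonal complement of the condition used in $C'_\nu$. If $P=(p)$, all the local complexes at $q$ become acyclic over $k$, because $\varepsilon$ takes a transcendental value on a Frobenius above $q$. In both cases the duality theorem \cite[Theorem 6.3.4]{Nek} has no error term over $k$, which gives the dimensions. In both cases $U_q\otimes k$ contains the whole local $H^0$, and there is no local $H^0$ at $p$. This gives the injectivity.
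\end{proof}

\subsection{Cyclotomic descent}

\begin{lem}\label{descent}
The module $\CX_\ord$ is torsion. If $\CF(E/K)$ generates its characteristic ideal, then $\CF(E/K)\notin I$, and its image in $\Lambda_\Q$ generates
\[
\Char_{\Lambda_\Q}\CX_\ord(E/\Q_\infty)\cdot\Char_{\Lambda_\Q}\CX_\ord(E^K/\Q_\infty).
\]
\end{lem}

\begin{proof}
The complex $\bar C=C_0\otimes\Lambda/I$ is the sum of the cyclotomic Selmer complexes of $E$ and $E^K$. In the analogue of \eqref{PT} for $\bar C$, the last term is finite, since $\Q_\infty$ is totally ramified at $p$. So $H^2(\bar C)$ contains $\CX_\ord(E/\Q_\infty)\oplus\CX_\ord(E^K/\Q_\infty)$ with finite index. This module is torsion by \cite[Theorem 17.4]{Kato}.

At a height one prime of $\Lambda_\Q$, the fibre of $\bar C$ has no $H^0$ or $H^3$. Away from $(p)$ this follows from the irreducibility of $V_pE$, and at $(p)$ from the transcendence of $\gamma^+$. So there $\bar C$ is given by a square matrix in degrees $1$ and $2$, and its $H^1$ vanishes. In particular $\bar C\otimes\Frac(\Lambda_\Q)$ is acyclic, and hence so is $C_0\otimes\Lambda_I$.

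This acyclicity identifies $\det^{-1}_\Lambda C_0$ with a fractional ideal generated by a unit of $\Lambda_I$. By Lemma \ref{basic}, that ideal is $(\CF(E/K))$. Determinants commute with base change, so its reduction modulo $I$ is $\det^{-1}\bar C=\Char H^2(\bar C)$.
\end{proof}

\subsection{The residually reducible case}
Let $K^\fp$ be the $\Z_p$-extension of $K$ unramified outside $\fp$. Every finite place of $K$ is finitely decomposed in it. We use the following theorem, due to Gillard \cite{Gil} for $p\geq5$ and Oukhaba--Vigui\'e \cite{OV} for $p=3$; a uniform proof is in \cite{CM}.

\begin{thm}\label{gillard}
Let $F/K$ be a finite abelian extension. The Galois group of the maximal abelian pro-$p$ extension of $FK^\fp$ unramified outside $\fp$ is finitely generated over $\Z_p$.
\end{thm}

\begin{prop}\label{reducible}
If $E[p]$ is not absolutely irreducible over $G_K$, then $H^2(C_\Gr)$ and $H^2(C_1)$ vanish after localization at $(p)$.
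\end{prop}

\begin{proof}
Let $k=\Frac(\Lambda/p)$. The local complexes away from $p$ are acyclic over $k$. Hence $C_\Gr\otimes k\simeq\mathcal C\otimes k$, where $\mathcal C$ is the perfect complex of $\Lambda/p$-modules
\[
\mathcal C=\Cone\big(\RG(G_{K,S},\bT/p)\to\RG(K_\fp,\bT/p)\big)[-1].
\]
Let $\Lambda'=\F_p[[\Gal(K^\fp/K)]]$. By Poitou--Tate duality, $H^2(\mathcal C\otimes_{\Lambda/p}\Lambda')$ is dual to the $H^1$ of
\[
\Cone\Big(\RG(G_{K^\fp,S},M)\to\bigoplus_{w}\RG(K^\fp_w,M)\Big)[-1],\qquad M=E[p].
\]
Here $w$ runs through the finitely many places over $S$ not dividing $\fp$.

We claim that this $H^1$ is finite. After a finite extension of scalars, $M$ is an extension of two characters of $G_K$. So we may assume that $M$ is a character, which cuts out an abelian extension $F/K$ of degree prime to $p$. The local $H^0$ are finite. The global classes that are trivial at all $w$ restrict injectively to homomorphisms $G_{FK^\fp}\to M$ unramified outside $\fp$. By Theorem \ref{gillard} there are finitely many of these, which proves the claim.

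Thus the fibre of $\mathcal C$ at $\Frac(\Lambda')$ has no $H^2$. By semicontinuity $H^2(C_\Gr\otimes k)=0$. Then $H^2(C_1\otimes k)=0$ by \eqref{triangles} and Lemma \ref{basic}(2), and we conclude by Nakayama's lemma.
\end{proof}

\section{\texorpdfstring{$p$-adic $L$-functions}{p-adic L-functions}}\label{sec:L}

\subsection{\texorpdfstring{Two-variable $p$-adic $L$-functions}{Two-variable p-adic L-functions}}
A \emph{genus character} is a product $\kappa$ of some of the primary components of the Dirichlet character $\epsilon_K$. Its restriction to $G_K$ is unramified. Genus characters serve only to treat common factors of $N$ and $D_K$. If $(N,D_K)=1$ the reader may take $\kappa=1$, and for $p=3$ we always do so.

Let $\Gamma'$ be the Galois group of the $\Z_p$-extension of $K$ unramified outside $\fpb$. Let $\psi$ be its tautological character, with values in $\Lambda_\bg=\Z_p[[\Gamma']]$. We have $\Gamma_K=\Gamma'\times\Gal(\Q_\infty/\Q)$, and so $\Lambda=\Lambda_\bg\widehat\otimes\Lambda_\Q$. Let $f_\kappa$ be the newform of the twist $E^\kappa$, and let
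\[
\bg_\kappa=\sum_{(\mathfrak a,\fpb)=1}\kappa\psi(\mathfrak a)\,q^{\mathrm{Nm}\,\mathfrak a}\in\Lambda_\bg[[q]].
\]
This is a primitive cuspidal Hida family of tame level $|D_K|$ and tame character $\epsilon_K$. For every $\kappa$,
\begin{equation}\label{tensor}
T_pE^\kappa\otimes\Ind_K^\Q(\kappa\psi)\,\widehat\otimes\,\Lambda_\Q=\TT .
\end{equation}

Hida's construction (\cite[Theorem 5.1d]{Hida}, \cite[Theorem 7.7.2]{KLZ}) gives $L_p(f_\kappa,\bg_\kappa)\in\Lambda[1/p]$ and $L_p(\bg_\kappa,f_\kappa)\in\Frac\Lambda$. Each interpolates the critical values of the imprimitive Rankin--Selberg $L$-function in the range where the first form has the larger weight. These values are multiplied by explicit factors at $p$ and $\infty$, and divided by the Petersson norm of the first form on $\Gamma_1$ of its level.

The imprimitive Euler factor at $q$ is formed with the tensor product of the two spaces of inertia invariants. It can differ from the true factor only if $q\mid D_K$, and then the missing part comes from $(V_pE^{\kappa\epsilon_K})^{I_q}$. Let $\CE_\kappa\in\Lambda\setminus\{0\}$ be the product of the missing Euler polynomials. At a prime $q\mid D_K$ the curves $E$ and $E^K$ cannot both be semistable. So $\kappa$ can be chosen so that $E^{\kappa\epsilon_K}$ has additive reduction at every $q\mid D_K$, and then $\CE_\kappa=1$. If $(N,D_K)=1$, then $\kappa=1$ has this property.

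Let $\alpha_p$ be the unit root of Frobenius on $E$. Put $H_p=(1-p\alpha_p^{-2})(1-\alpha_p^{-2})$ and $\Omega_E=\int_{E(\mathbb C)}|\omega_E\wedge\bar\omega_E|$, where $\omega_E$ is a N\'eron differential. Up to units, $\CL_p^{\PR}(E/K)\in\Lambda[1/p]$ and $\CL_p^{II}(E/K)\in\Frac\Lambda$ are defined by
\begin{equation}\label{defL}
\CE_\kappa\CL_p^{\PR}(E/K)=H_p\,\frac{8\pi^2\langle f_\kappa,f_\kappa\rangle}{\Omega_{E^\kappa}}\,L_p(f_\kappa,\bg_\kappa),\qquad
\CE_\kappa\CL_p^{II}(E/K)=L_p(\bg_\kappa,f_\kappa).
\end{equation}
The interpolation formulas show that these definitions do not depend on $\kappa$. Indeed, the factors at $p$ and $\infty$ depend only on the tensor product and on the adjoint of the first form. The ratio $\Omega_{E^\kappa}/\Omega_E$ is a $p$-adic unit. The Petersson norms of the specializations of $\bg_\kappa$ are independent of $\kappa$, since their levels and the absolute values of their Fourier coefficients are.

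For $(N,D_K)=1$ we recover the functions of \cite[\S\S2.2, 2.4]{CGS} and \cite[\S3]{YZ}. After scaling by a unit, the interpolation formula takes Perrin-Riou's form \cite[Theorem 1.1]{PR}: if $\xi$ has finite order and its conductor has norm $p^n$, then
\begin{equation}\label{interp}
\CL_p^{\PR}(E/K)(\xi)=W(\xi)\frac{p^{n/2}}{\alpha_p^{n}}\prod_{v\mid p}\Big(1-\frac{\xi(v)}{\alpha_p}\Big)\Big(1-\frac{\xi^{-1}(v)}{\alpha_p}\Big)\frac{L(E/K,\xi^{-1},1)}{\Omega_E}.
\end{equation}
Here $W(\xi)$ is the root number, and $\xi^{\pm1}(v)=0$ if $\xi$ ramifies at $v$. By the functional equation, exchanging $\xi$ and $\xi^{-1}$ changes this function only by a unit.

The period $\Omega_E$ agrees with the product of the real periods of $E$ and $E^K$ up to a $p$-adic unit. So, as in \cite[Proposition 2.2.4]{CGS}, formula \eqref{interp} gives
\begin{equation}\label{factor}
\big(\CL_p^{\PR}(E/K)\bmod I\big)=\big(\CL_p^{\MSD}(E)\,\CL_p^{\MSD}(E^K)\big).
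\end{equation}
Here $\CL_p^{\MSD}$ is the Mazur--Swinnerton-Dyer function for the N\'eron period, which is nonzero by Rohrlich's theorem.

The function $\CL_p^{II}(E/K)$ is nonzero, because it interpolates values of absolutely convergent Euler products. Greenberg's function is
\begin{equation}\label{defGr}
\CL_p^{\Gr}(E/K)=\mathcal K\cdot\CL_p^{II}(E/K).
\end{equation}
Here $\mathcal K$ is the class number of $K$ times the anticyclotomic Katz $p$-adic $L$-function, as in \cite[\S3.4]{YZ}. We absorb into $\mathcal K$ any constant coming from the normalization of the Petersson norm of theta series. We shall only use that $\mathcal K$ does not depend on $E$.

\subsection{Beilinson--Flach classes}
We recall what we need from Kings--Loeffler--Zerbes \cite{KLZ}. Let $\bff$ and $\bg$ be primitive cuspidal Hida families. Let $M(\bff)^*$ and $M(\bg)^*$ be the corresponding summands in the ordinary cohomology of the towers of open modular curves. No residual hypothesis is made.
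\begin{enumerate}
\item[(K1)] There is an exact sequence of $G_{\Q_p}$-modules $0\to M^+(\bg)\to M(\bg)^*\to M^-(\bg)\to0$. The quotient $M^-(\bg)$ is unramified. The submodule $M^+(\bg)$ is free of rank one over the cuspidal Hecke algebra, and its Dieudonn\'e module is trivialized by a functional $\omega_\bg$. There is also a nonzero functional $\eta_\bg$ on the Dieudonn\'e module of $M^-(\bg)$, with values in the fraction field of the coefficient ring \cite[Theorem 7.2.3, Proposition 10.1.1]{KLZ}.
\item[(K2)] For $c>1$ prime to $6p$ and to the levels, and $m$ prime to $cp$ and to the levels, there are classes ${}_c\mathcal{BF}_m$ over $\Q(\mu_m)$ in the cyclotomic deformation of $M(\bff)^*\widehat\otimes M(\bg)^*$. At $p$ they vanish in $M^-(\bff)\widehat\otimes M^-(\bg)$. For a prime $\ell\nmid m$, the norm of ${}_c\mathcal{BF}_{m\ell}$ is a multiple of ${}_c\mathcal{BF}_m$. The multiplier is congruent modulo $\ell-1$ to a unit times the Euler polynomial at $\ell$ (\cite[Theorem A, Proposition 8.1.7]{KLZ}, \cite[Theorem 3.4.1]{LLZ}).
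\item[(K3)] Perrin-Riou's logarithm on the cyclotomic deformation of a rank one family, with nonconstant unramified part, is injective with pseudo-null cokernel \cite[\S8.2]{KLZ}. The logarithms of ${}_c\mathcal{BF}_1$, paired with $\eta_\bff\otimes\omega_\bg$ and with $\omega_\bff\otimes\eta_\bg$, are unit multiples of $u_cL_p(\bff,\bg)$ and $u_cL_p(\bg,\bff)$ respectively \cite[Theorem 10.2.2]{KLZ}. Here $u_c=c^2-c^{2\mathbf j-\mathbf k-\mathbf k'}\chi_\bff(c)^{-1}\chi_\bg(c)^{-1}$, where $\mathbf j,\mathbf k,\mathbf k'$ are the cyclotomic and weight variables and $\chi_\bff,\chi_\bg$ are the tame characters.
\item[(K4)] Suppose that $\bff$ passes through the $p$-stabilization of a newform $f$ of weight two, trivial character and level $N_f$ prime to $p$, with unit root $\alpha$. Specialization followed by $\mathrm{pr}_{1*}-\alpha^{-1}\mathrm{pr}_{2*}$ maps $M(\bff)^*$ to the $f$-isotypic quotient of $H^1(Y_1(N_f)_{\overline\Q},\Z_p(1))$. Under this map, $\omega_\bff$ and $\eta_\bff$ correspond to $\omega_f$ and $\pm H_p^{-1}\eta_f$. Here $\eta_f$ is the unit root class with $\langle\omega_f,\eta_f\rangle=1$ on $X_1(N_f)$ \cite[\S7.3, Proposition 10.1.1]{KLZ}.
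\end{enumerate}
The paper \cite{KLZ} assumes $p\geq5$. For $p=3$ we need these facts only for the family $\bg_1$ and for $(N,D_K)=1$, where we take them from \cite[\S\S4--5]{BSTW}; see also \cite[\S4]{CGS}.

For $x\in H^1(K_v,\bT^\pm)$ and a height one prime $P$, let $\ind_P(x)$ be the length of $H^1(K_v,\bT^\pm)_P/\Lambda_Px$. For a Galois module $M$, put $M_m=M\otimes\Z_p[\Gal(\Q(\mu_m)/\Q)]$.

\begin{prop}\label{BF}
For each genus character $\kappa$ there are $s_\kappa\in\Lambda\setminus p\Lambda$ and $s'_\kappa\in(\Frac\Lambda)^\times$, independent of $E$, with the following property. After replacing $E$ by an isogenous curve, there are classes $z_m\in H^1(G_{K,Sm},\bT_m)$, for all square-free $m$ prime to a fixed integer, such that:
\begin{enumerate}
\item $z_m$ vanishes in $H^1(K_\fp,\bT^-_m)$, and its image in $H^1(K_{\fpb},\bT^-_m)$ is divisible by $s_\kappa$;
\item the image of $z_m$ in $H^1(G_{K,Sm},\bT)$ is $\big(\prod_{\ell\mid m}Q_\ell\big)z_1$, where $Q_\ell\in\Lambda$ is congruent modulo $\ell-1$ to a unit times $\det(1-\mathrm{Frob}_\ell\mid\TT)$;
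\item for every height one prime $P$,
\[
\ind_P(\loc^-z_1)=\ord_P\big(s_\kappa\CE_\kappa\CL_p^{\PR}(E/K)\big),\qquad
\ind_P(\loc^+z_1)=\ord_P\big(s'_\kappa\CE_\kappa\CL_p^{II}(E/K)\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The curve.} We follow Wuthrich \cite{Wut}. Put $f=f_\kappa$, and let $E'_0$ be the optimal quotient of $X_0(N_f)$ attached to $f$. Its Manin constant is prime to $p$ \cite[Corollary 4.1]{Maz}. The images of the cusps generate a finite Galois-stable subgroup $Z$, whose points are defined over a field unramified at $p$. As $p>2$, the group $Z$ injects into the reduction. So the isogeny $E'_0\to E'=E'_0/Z$ is \'etale at $p$.

We obtain a map $\pi':X_1(N_f)\to E'$ which sends every cusp to $0$, and for which $\pi'^*\omega_{E'}$ is a $p$-adic unit times $\omega_f$. It induces
\[
H^1(Y_1(N_f)_{\overline\Q},\Z_p(1))=H_1(X_1(N_f),\text{cusps};\Z_p)\longrightarrow T_pE'.
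\]
Replace $E$ by the twist of $E'$ by $\kappa$, so that $E^\kappa=E'$. Then $\omega_f$ trivializes the Dieudonn\'e module of $(T_pE')^+$. Pullback multiplies the de Rham pairing by $\deg\pi'$, so $\deg(\pi')\eta_f$ trivializes that of $(T_pE')^-$. Moreover $\deg\pi'$ is a $p$-adic unit times $8\pi^2\langle f,f\rangle/\Omega_{E'}$.

\emph{The CM family.} Let $\CH$ and $\CH^\pm$ be the base changes of $M(\bg_\kappa)^*$ and $M^\pm(\bg_\kappa)$ to $\Lambda_\bg$. Then $\CH^+$ is free of rank one, and $\CH^+\to\CH\to\CH^-\to0$ is exact. Over $\Frac\Lambda_\bg$, the representation $\CH$ becomes isomorphic to $\mathcal I=\Ind_K^\Q(\kappa\psi)$. Scaling such an isomorphism gives a $G_\Q$-map $\iota:\CH\to\mathcal I$ whose image is not contained in $p\mathcal I$. The representation $\mathcal I\otimes\Frac(\Lambda_\bg/p)$ is irreducible, so $\iota$ is surjective after localization at $(p)$.

As a $G_{\Q_p}$-module, $\mathcal I$ is the sum of an unramified line $\mathcal I_\fp$ and a ramified line $\mathcal I_{\fpb}$. We have $\iota(\CH^+)=s_\kappa\mathcal I_{\fpb}$ for some $s_\kappa\in\Lambda_\bg$. If $p$ divided $s_\kappa$, then $\mathcal I\otimes\Frac(\Lambda_\bg/p)$ would be spanned by a quotient of $\CH^-$. It would then be unramified at $p$, which it is not. So $p\nmid s_\kappa$. The map $\iota$ also identifies $\CH^-$ generically with $\mathcal I_\fp$. Choose $s'_\kappa$ so that $s'_\kappa\eta_{\bg_\kappa}$ trivializes the Dieudonn\'e module of $\mathcal I_\fp$. None of these choices involves $E$.

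\emph{The classes.} Choose $c\equiv1\bmod p$ with $\epsilon_K(c)=-1$. Then $u_c\equiv2$ modulo the maximal ideal, so $u_c$ is a unit. Let $z_m$ be the image of ${}_c\mathcal{BF}_m$ under the map of (K4), the maps $\pi'_*$ and $\iota$, the identification \eqref{tensor}, and Shapiro's lemma.

By (K2), the projection of the local class to $(T_pE')^-\otimes\CH$ comes from $(T_pE')^-\otimes\CH^+$. The map $\CH^+\to\mathcal I_{\fpb}$ is $s_\kappa$ times an isomorphism of $G_{\Q_p}$-modules. This gives (1). Statement (2) is the norm relation in (K2). Statement (3) follows from (K3), (K4), the trivializations above and \eqref{defL}.
\end{proof}

\section{An Euler system bound}

\begin{thm}\label{ES}
Let $P\ne I$ be a height one prime of $\Lambda$. If $P=(p)$, assume that $E[p]$ is absolutely irreducible over $G_K$. Let $(z_m)$ be classes satisfying (1) and (2) of Proposition \ref{BF}, with some nonzero $s\in\Lambda$ in place of $s_\kappa$. Then
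\[
\ord_P(s)+\length H^2(C_0)_P\leq\ind_P(\loc^-z_1).
\]
\end{thm}

The proof occupies this section. Put
\[
A=\Lambda/P,\qquad k=\Frac A,\qquad W=\TT\otimes A,\qquad W'=\Hom_A(W,A(1)).
\]
Fix a generator of $\Z_p(1)$. Let $H\subset G_S$ be the subgroup fixing $K_\infty(E[p^\infty])$. It is normal, and it acts trivially on $W$, $W'$ and $A(1)$.

\subsection{The Galois representation modulo \texorpdfstring{$P$}{P}}

\begin{lem}\label{image}
\begin{enumerate}
\item $W\otimes\bar k$ is an irreducible representation of $G_S$, and it has no nonzero symmetric equivariant pairing with values in $\bar k(1)$.
\item Restriction to $H$ is injective on $H^1(G_S,W)\otimes k$ and on $H^1(G_S,W')\otimes k$.
\item There is an element $\sigma_0$ in the commutator subgroup of $G_{K,S}$ with $2-\tr(\sigma_0\mid T)\notin P$.
\end{enumerate}
\end{lem}

\begin{proof}
Under our assumptions, $T\otimes\bar k$ is irreducible over $G_K$. As $P\ne I$, the characters $\varepsilon$ and $\varepsilon^\tau$ are distinct modulo $P$. They take values in a pro-$p$ group, so their squares are distinct too. Hence $T\otimes\varepsilon$ and $T\otimes\varepsilon^\tau$ have different determinants over $\bar k$, and $W\otimes\bar k$ is irreducible by Mackey's criterion.

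Suppose that $W\otimes\bar k\simeq W'\otimes\bar k$. Comparing determinants gives $\varepsilon\varepsilon^\tau=1$ modulo $P$. Then $\Ind\varepsilon$ is dihedral and has an invariant symmetric form. The product of this form with the Weil pairing is alternating. By Schur's lemma every equivariant pairing is a multiple of it, which proves (1).

For (2), put $\mathcal G=\Gal(K_\infty(E[p^\infty])/K)$ and $\mathcal G_0=\Gal(K_\infty(E[p^\infty])/K_\infty)$. By Shapiro's lemma it is enough to show that $H^1(\mathcal G,T\otimes A(\varepsilon^{\pm1}))\otimes k=0$. The group $\mathcal G_0$ is a compact $p$-adic Lie group. For $i=0,1$ we have
\[
H^i(\mathcal G_0,T\otimes A(\varepsilon^{\pm1}))\otimes k=H^i(\mathcal G_0,T\otimes k_0)\otimes_{k_0}k(\varepsilon^{\pm1}),
\]
and the first factor on the right is finite dimensional over $k_0$. If $\gamma\in\Gamma_K$ is transcendental as in Lemma \ref{basic}(1), then $\gamma-1$ is invertible on these spaces. Inflation--restriction now gives (2).

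Suppose that (3) fails. Then the commutator subgroup acts unipotently on $T\otimes k$, so it has a nonzero space of fixed vectors. This space is $G_K$-stable, and hence is everything. So $G_K$ has abelian image, contrary to absolute irreducibility.
\end{proof}

Every $\sigma\in H\sigma_0$ fixes $\mu_{p^\infty}$ and $K_\infty$. On $\TT$ and on its dual, $\sigma-1$ has determinant $(2-\tr(\sigma_0\mid T))^2\notin P$.

\subsection{Bilinear forms on Selmer groups}
Fix $\nu\in\{0,1\}$. Choose $1$-cocycles of $C_\nu\otimes A$ and of $C'_\nu\otimes A$ which give bases of
\[
X_\nu=H^1(C_\nu\otimes k)\quad\text{and}\quad X'_\nu=H^1(C'_\nu\otimes k).
\]
These spaces have dimensions $h_\nu+\nu$ and $h_\nu$. Let $C(A(1))$ be the Selmer complex of $A(1)$ with $U_p=0$ and the unramified condition at the other $q\in S$. The formula
\begin{equation}\label{cup}
(a,a^+,\alpha)\cup(b,b^+,\beta)=\big(a\cup b,\ a^+\cup b^+,\ \alpha\cup b^++(-1)^{\deg a}a\cup\beta\big)
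\end{equation}
defines a pairing of $C_\nu\otimes A$ and $C'_\nu\otimes A$ into $C(A(1))$.

Let $x=(a,a^+,\alpha)$ and $y=(b,b^+,\beta)$ be two of the chosen cocycles. The local conditions for $A(1)$ have no $H^2$, so $a\cup b$ is a coboundary at each $q\in S$. The map $H^2(G_S,A(1))\to\bigoplus_{q\in S}H^2(\Q_q,A(1))$ is injective, because $\Z[1/S]$ has trivial class group. Hence $a\cup b=de$ for a continuous cochain $e:G_S\to A(1)$. Explicitly,
\begin{equation}\label{e}
e(gg')=e(g)+ge(g')-\langle a(g),gb(g')\rangle .
\end{equation}
Similarly $a^+\cup b^+=de^+$ for a cochain $e^+$ in the local conditions. Then
\begin{equation}\label{u}
x\cup y-d(e,e^+,0)=\big(0,0,(u_q)_{q\in S}\big),
\end{equation}
where $u_q$ is a cocycle, with class in $H^1(\Q_q,A(1))=\Q_q^\times\widehat\otimes A$. We may change $e$ by a cocycle in any class of $H^1(G_S,A(1))=\Z[1/S]^\times\otimes A$. We do this so that each $u_q$ lies in $\Z_q^\times\widehat\otimes A$.

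For $\sigma\in G_S$ such that $\sigma-1$ is invertible on $W'\otimes k$, define
\[
B_\sigma(x,y)=e(\sigma)+\big\langle a(\sigma),\ \sigma(\sigma-1)^{-1}b(\sigma)\big\rangle\in k .
\]
We extend $a$ and $b$ linearly, and $e$ and $B_\sigma$ bilinearly, from the chosen bases to $X_\nu\otimes\bar k$ and $X'_\nu\otimes\bar k$. Equation \eqref{e} continues to hold.

\begin{prop}\label{generic}
There are $\sigma_1,\dots,\sigma_r\in H\sigma_0$ such that, for $\nu=0$ and $\nu=1$, the set of $t\in\bar k^r$ for which $\sum_it_iB_{\sigma_i}$ has rank less than $h_\nu$ has codimension at least $\nu+1$.
\end{prop}

\begin{proof}
Let $x\in X_\nu\otimes\bar k$ and $y\in X'_\nu\otimes\bar k$ be nonzero. We first show that $B_\sigma(x,y)\neq0$ for some $\sigma\in H\sigma_0$. Suppose not. Let $g$ be the commutator of $g_1,g_2\in H$. Then $a(g)=b(g)=0$, and \eqref{e} gives
\begin{equation}\label{comm}
0=B_{g\sigma_0}(x,y)-B_{\sigma_0}(x,y)=e(g)=\langle a(g_2),b(g_1)\rangle-\langle a(g_1),b(g_2)\rangle .
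\end{equation}
Let $M\subset(W\oplus W')\otimes\bar k$ be the span of the vectors $(a(g),b(g))$ for $g\in H$. It is $G_S$-stable. Both of its projections are nonzero, by Lemmas \ref{basic}(3) and \ref{image}(2). By irreducibility, $M$ is either the whole space or the graph of an isomorphism. The identity \eqref{comm} extends bilinearly to $M$, which excludes the first case. In the second case it says that the isomorphism defines a symmetric pairing, which contradicts Lemma \ref{image}(1).

Now choose $\sigma_1,\dots,\sigma_r$ so that, for both values of $\nu$, the $B_{\sigma_i}$ span the same space as all the $B_\sigma$ with $\sigma\in H\sigma_0$. We have shown that for each $y\ne0$ the map $t\mapsto\sum t_iB_{\sigma_i}(\cdot,y)$ is onto the dual of $X_\nu\otimes\bar k$. If $h_\nu>0$, the variety of pairs $(t,[y])$ with $\sum t_iB_{\sigma_i}(\cdot,y)=0$ therefore has dimension
\[
(h_\nu-1)+r-(h_\nu+\nu)=r-\nu-1.
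\]
It projects onto the set in the statement. If $h_\nu=0$, that set is empty. (This is the usual count for $1$-generic matrices \cite{Eis}.)
\end{proof}

\subsection{Auxiliary primes}
For each $n\ge1$, use the Chebotarev density theorem to choose distinct primes $\ell_1,\dots,\ell_r\equiv1\bmod p^n$, depending on $n$, with Frobenius elements $\phi_i\in G_S$ which tend to $\sigma_i$ as $n\to\infty$. We choose them so that $z_m$ is defined for $m=\ell_1\cdots\ell_r$. Let $\chi_i:G_{Sm}\to\Z/p^n$ be a surjective character of conductor $\ell_i$. Put
\[
R=\Lambda[[Y_1,\dots,Y_r]],\qquad R_n=R/\big((1+Y_i)^{p^n}-1:1\le i\le r\big).
\]
Let $G_{Sm}$ act on $R_n$ through $\prod_i(1+Y_i)^{\chi_i}$.

Let $C_{\nu,n}$ be the Selmer complex of $\TT\otimes_\Lambda R_n$ over $G_{Sm}$, with the same conditions as before at $S$ and no condition at the $\ell_i$. Let $C_n^-=\RG(K_{\fpb},\bT^-\otimes_\Lambda R_n)$. These complexes are perfect over $R_n$, and they form an exact triangle $C_{0,n}\to C_{1,n}\to C_n^-$. The description \eqref{H1} holds for $C_{1,n}$ as well, so $z_m$ gives a class in $H^1(C_{1,n})$.

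Inflation gives a map $j_n:C_\nu\to C_{\nu,n}\otimes_{R_n}\Lambda$. By the localization sequence,
\begin{equation}\label{cone}
\Cone(j_n)\simeq\bigoplus_i\big[\TT(-1)\xrightarrow{\phi_i-1}\TT(-1)\big],
\end{equation}
placed in degrees $1$ and $2$. Base change along $R_n\to(A/p^n)[Y_i]/(Y_i^2)$ gives a Bockstein map
\[
\partial_i:H^1(C_{\nu,n}\otimes A/p^n)\to H^2(C_{\nu,n}\otimes A/p^n).
\]
On cochains, $\partial_i$ is cup product with $\chi_i$. This preserves the local conditions because $\chi_i$ is unramified at $S$. On a free model of $C_{\nu,n}$, the map $\partial_i$ is given by the coefficient of $Y_i$ in the differential.

Put $\delta_n=\prod_i\det(\phi_i-1\mid W')\in A$. We take $n$ large enough that $\delta_n\neq0$.

\begin{lem}\label{bock}
There are $c_{i,n}\in\Z_p^\times$ and, for each chosen cocycle $y$, a morphism $\lambda_{y,n}:C_{\nu,n}\otimes A\to A[-2]$ in the derived category, such that for each chosen cocycle $x$,
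\[
\lambda_{y,n}(\partial_ij_nx)=c_{i,n}\,\delta_nB_{\phi_i}(x,y)\quad\text{in }A/p^n .
\]
\end{lem}

\begin{proof}
Put $\beta_i=\delta_n(\phi_i-1)^{-1}b(\phi_i)\in W'$. On $G_{\Q_{\ell_i}}$ the cocycles $\delta_nb$ and $d\beta_i$ are unramified and agree at $\phi_i$, so they are equal. Thus $\delta_ny$, together with the $\beta_i$, is a cocycle $\tilde y$ in the Selmer complex of $W'$ over $G_{Sm}$ with the strict condition $U_{\ell_i}=0$.

Cup product with $\tilde y$ maps $C_{\nu,n}\otimes A$ to the Selmer complex of $A(1)$ which is strict at the primes dividing $pm$ and unramified at the other primes of $S$. It is given by \eqref{cup}, with component $(-1)^{\deg a}a\cup\beta_i$ at $\ell_i$. The top cohomology of the target is $H^3$, which the sum of the local invariants identifies with $A$. This defines $\lambda_{y,n}$.

By \eqref{u}, the cocycle $x\cup\tilde y-\delta_nd(e,e^+,0)$ has only local components. They are $\delta_nu_q$ at $q\in S$, and
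\[
u_{\ell_i}=-(\delta_ne+a\cup\beta_i)|_{G_{\Q_{\ell_i}}}
\]
at $\ell_i$. The cocycle $u_{\ell_i}$ is unramified, and its value at $\phi_i$ is $-\delta_nB_{\phi_i}(x,y)$.

Up to a universal sign, $\lambda_{y,n}(\chi_i\cup x)$ is the sum of the local invariants of the cup products of $\chi_i$ with these components. At $q\in S$ the term vanishes, since $\chi_i$ is unramified and $u_q$ comes from the units. At $\ell_{i'}$ with $i'\ne i$ it vanishes, since both classes are unramified. At $\ell_i$ the character $\chi_i$ is totally ramified. So pairing with it is a unit multiple of evaluation at Frobenius on $H^1_{\ur}(\Q_{\ell_i},\mu_{p^n})$. The formula follows.
\end{proof}

\subsection{Proof of Theorem \ref{ES}}
\emph{Step 1: passage to the limit.} Represent $C_{1,n}$ and $C_n^-$ by minimal complexes of finite free $R_n$-modules. Represent the localization map by a chain map $\varphi_n$, and $C_{0,n}$ by $\Cone(\varphi_n)[-1]$. By \eqref{cone}, the ranks are bounded independently of $n$. Fix finite free models for the $C_\nu$, and a minimal one for $C^-=\RG(K_{\fpb},\bT^-)$. Choose bases so that $C_n^-\otimes\Lambda=C^-$.

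Represent $j_n$ and $\lambda_{y,n}$ by chain maps. By \eqref{cone}, multiplication by $\prod_i\det(\phi_i-1\mid\TT(-1))$ on $\Cone(j_n)$ is null-homotopic; choose a homotopy. Choose a cocycle $\tilde z_n$ for $z_m$. Choose also a cocycle $w_n$ and a cochain $v_n$ of $C_n^-$ with $\varphi_n(\tilde z_n)=sw_n+dv_n$.

These data, together with the $c_{i,n}$ and $\prod_iQ_{\ell_i}$, form a bounded number of matrices of bounded size. Lift their entries to the compact ring $R$, and pass to a subsequence along which the sizes are constant and the entries converge. The kernel of $R\to R_n$ lies in the $n$th power of the maximal ideal. So all the identities among the matrices hold in the limit.

Put $\delta=(2-\tr(\sigma_0\mid T))^{2r}\notin P$. We obtain finite free complexes $C_{1,\infty}$ and $C_\infty^-$ over $R$, a map $\varphi$ between them, and $C_{0,\infty}=\Cone(\varphi)[-1]$. They have the following properties.
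\begin{enumerate}
\item[(a)] $C_\infty^-\otimes_R\Lambda=C^-$. There are maps $j:C_\nu\to C_{\nu,\infty}\otimes_R\Lambda$ whose cones have cohomology killed by $\delta$. They are therefore quasi-isomorphisms at $P$.
\item[(b)] There are $c_i\in\Z_p^\times$ and linear forms $\lambda_y$ on $H^2(C_{\nu,\infty}\otimes k)$ such that the Bockstein maps over $k$ satisfy $\lambda_y(\partial_ijx)=c_i\delta B_{\sigma_i}(x,y)$.
\item[(c)] There are classes $z\in H^1(C_{1,\infty})$ and $w\in H^1(C_\infty^-)$ with $\varphi(z)=sw$. The image of $sw$ in $H^1(C^-)$ is a unit multiple of $\delta\,\loc^-z_1$.
\end{enumerate}
For (b) we use Lemma \ref{bock} and the continuity of $a$, $b$ and $e$. For (c) we use the norm relation and the congruences $\ell_i\equiv1\bmod p^n$.

\emph{Step 2: minors.} Let $\CO$ be the localization of $R$ at the prime $(P,Y_1,\dots,Y_r)$. It is a regular local ring with residue field $k$, and $\CO/(Y_1,\dots,Y_r)=\Lambda_P$. By (a) and Lemma \ref{basic}, the minimal models over $\CO$ are
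\[
C_{\nu,\infty}\otimes\CO\simeq\big[\CO^{h_\nu+\nu}\xrightarrow{D_\nu}\CO^{h_\nu}\big],\qquad C_\infty^-\otimes\CO\simeq\CO[-1].
\]
The ring $\CO/P\CO$ is regular, with parameters $Y_1,\dots,Y_r$. Over it, $D_\nu$ has no constant term, and its linear term is $\sum_iY_i\partial_i$. By (b), the rank of $\sum t_i\partial_i$ is at least that of $\sum t_ic_iB_{\sigma_i}$. So by Proposition \ref{generic}, the maximal minors of the linear term vanish simultaneously only in codimension at least $\nu+1$.

For $\nu=0$ this shows that
\begin{equation}\label{det0}
\det D_0\notin P\CO .
\end{equation}
For $\nu=1$ it shows that the maximal minors of $D_1$ have no common prime factor in $\CO$. Indeed, such a factor would be nonzero modulo $P$. Its initial form in $k[Y_1,\dots,Y_r]$ would have positive degree, and it would divide every maximal minor of the linear term.

\emph{Step 3: divisibility.} Let $\mathbf v\in\CO^{h_1+1}$ be the vector of signed maximal minors of $D_1$, with $\mathbf v=1$ if $h_1=0$. Since $\CO$ is factorial, Step 2 gives $\ker D_1=\CO\mathbf v$. So $z=\theta\mathbf v$ for some $\theta\in\CO$.

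View $\varphi$ as a linear form on $\CO^{h_1+1}$. Then $C_{0,\infty}\otimes\CO$ is also represented by the square matrix $(D_1,\varphi)$, whose determinant is $\pm\varphi(\mathbf v)$. Hence $\varphi(\mathbf v)$ and $\det D_0$ differ by a unit. By (c),
\[
\theta\,\varphi(\mathbf v)=sw .
\]
In $\CO$, the element $s$ is a unit times a power of a generator of the prime ideal $P\CO$. By \eqref{det0} it is prime to $\varphi(\mathbf v)$. Therefore $\det D_0$ divides $w$.

Now set $Y_1=\dots=Y_r=0$. By (a), $\det D_0$ becomes a generator of the Fitting ideal of $H^2(C_0)_P$. By (c), $sw$ becomes a unit multiple of $\loc^-z_1$ in $H^1(C^-)_P=\Lambda_P$. This proves the theorem. \qed

\section{\texorpdfstring{Main conjectures over $K_\infty$}{Main conjectures over the two-variable tower}}

\subsection{The Euler system divisibility}

\begin{thm}\label{div}
Some curve isogenous to $E$ satisfies \eqref{upper}. If $E[p]$ is irreducible over $G_\Q$, then $E$ itself does.
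\end{thm}

\begin{proof}
Choose $\kappa$ with $\CE_\kappa=1$, and replace $E$ by the curve of Proposition \ref{BF}. By Lemma \ref{basic}(2), we must show that
\[
\length H^2(C_0)_P\le\ord_P\CL_p^{\PR}(E/K)
\]
for every height one prime $P$.

For $P=I$ the left side is zero by Lemma \ref{descent}. Suppose next that $P=(p)$ and that $E[p]$ is not absolutely irreducible over $G_K$. By Proposition \ref{reducible} and \eqref{triangles}, $H^2(C_0)_P$ is the cokernel of $\loc^-$ on $H^1$. So its length is at most $\ind_P(\loc^-z_1)$, which equals $\ord_P\CL_p^{\PR}(E/K)$ because $p\nmid s_\kappa$. In every other case, Theorem \ref{ES} and Proposition \ref{BF}(3) give the inequality.

If $E[p]$ is irreducible over $G_\Q$, any two curves in the isogeny class are related by an isogeny of degree prime to $p$. Such an isogeny changes neither side of \eqref{upper}, up to units.
\end{proof}

\subsection{The cyclotomic line}
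For a curve $E'/\Q$ with good ordinary reduction at $p$, consider the fractional ideal of $\Lambda_\Q$
\[
\Delta(E')=\big(\CL_p^{\MSD}(E')\big)\cdot\big(\Char_{\Lambda_\Q}\CX_\ord(E'/\Q_\infty)\big)^{-1}.
\]
By Lemma \ref{descent} and \eqref{factor},
\begin{equation}\label{defect}
\big(\CL_p^{\PR}(E/K)/\CF(E/K)\bmod I\big)=\Delta(E)\Delta(E^K).
\end{equation}
We use two known results.

\begin{thm}\label{known}
\begin{enumerate}
\item \textup{(\cite[Theorem 1.2(1)]{YZ})} Suppose that every prime dividing $pN$ splits in $K$, that $D_K$ is odd and different from $-3$, and that $E[p]$ is absolutely irreducible over $G_K$. Then $\CL_p^{\PR}(E/K)$ divides $\CF(E/K)$.
\item \textup{(\cite[Theorem A]{CGS}, \cite[Theorem 3.0.10]{KY})} If $E[p]$ is reducible over $G_\Q$, then $\Delta(E)=(1)$.
\end{enumerate}
\end{thm}

\begin{prop}\label{line}
We have $\Delta(E)\Delta(E^K)=(1)$.
\end{prop}

\begin{proof}
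If $E[p]$ is reducible over $G_\Q$, apply Theorem \ref{known}(2) to $E$ and $E^K$. Suppose that it is irreducible. Being odd, it is then absolutely irreducible. For $p\ge5$ the proposition follows from \cite[Theorem C]{Xu}; the argument below works for all odd $p$.

Choose primes $q_1\equiv-1$ and $q_2\equiv1$ modulo $8pND_K$, and put
\[
K_1=\Q(\sqrt{-q_1}),\qquad K_2=\Q(\sqrt{-q_1q_2}),\qquad K_3=\Q(\sqrt{D_Kq_2}).
\]
Let $E_1=E^{K_1}$ and $E_2=(E^K)^{K_2}$. Then $E_2=E_1^{K_3}$.

Every prime dividing $pND_K$ splits in $K_1$ and in $K_2$. Both fields ramify at $q_1$, where $E[p]$ and $E^K[p]$ are unramified. So restriction to these fields does not change the images of the two representations. Theorem \ref{known}(1) therefore applies to $(E,K_1)$ and to $(E^K,K_2)$. By \eqref{defect}, the ideals
\[
\big(\Delta(E)\Delta(E_1)\big)^{-1}\quad\text{and}\quad\big(\Delta(E^K)\Delta(E_2)\big)^{-1}
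\]
are integral.

The field $K_3$ is imaginary, and $p$ splits in it. It ramifies at $q_2$, where $E_1$ has good reduction, so $E_1$ does not have complex multiplication by $K_3$. If $(N,D_K)=1$, the conductor of $E_1$ is prime to the discriminant of $K_3$. So Theorem \ref{div} applies to $(E_1,K_3)$, and $\Delta(E_1)\Delta(E_2)$ is integral.

Multiplying these three ideals, we find that $(\Delta(E)\Delta(E^K))^{-1}$ is integral. Its inverse is integral by Theorem \ref{div} for $(E,K)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\emph{Part (1).} The module $\CX_\ord$ is torsion by Lemma \ref{descent}. For the curve given by Theorem \ref{div}, the quotient $\CL_p^{\PR}(E/K)/\CF(E/K)$ lies in $\Lambda$. It is a unit modulo $I$, by \eqref{defect} and Proposition \ref{line}. As $\Lambda$ is local, it is a unit.

An isogeny changes both $\CL_p^{\PR}(E/K)$ and $\CF(E/K)$ only by units and powers of $p$. So for any curve in the class, the quotient is a unit times $p^a$ for some $a\in\Z$. Proposition \ref{line}, applied to that curve, shows that $a=0$.

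\emph{Part (2).} Let $\kappa$ be a genus character, with $\kappa=1$ if $p=3$. Suppose first that $E$ is the curve given by Proposition \ref{BF}. Let $P$ be a height one prime. The first triangle in \eqref{triangles} gives an exact sequence
\[
0\to H^1(C_1)_P\xrightarrow{\loc^-}H^1(K_{\fpb},\bT^-)_P\to\CX_{\ord,P}\to H^2(C_1)_P\to0 .
\]
So $H^1(C_1)_P$ is free of rank one, and $H^2(C_1)_P$ has finite length. Since $\CL_p^{II}(E/K)\ne0$, the class $\loc^+z_1$ is not torsion. The second triangle therefore gives
\[
0\to H^1(C_1)_P\xrightarrow{\loc^+}H^1(K_\fp,\bT^+)_P\to\CX_{\Gr,P}\to H^2(C_1)_P\to0 .
\]
Hence $\CX_\Gr$ is torsion, and
\[
\length\CX_{\Gr,P}-\ind_P(\loc^+z_1)=\length\CX_{\ord,P}-\ind_P(\loc^-z_1).
\]
We insert Proposition \ref{BF}(3) and part (1). The factors $\CE_\kappa$ cancel, and we obtain
\begin{equation}\label{ratio}
\Char_\Lambda\CX_\Gr(E/K_\infty)=\big(s'_\kappa s_\kappa^{-1}\,\CL_p^{II}(E/K)\big).
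\end{equation}
Both sides depend only on the isogeny class of $E$. For the left side, only the prime $(p)$ at an Eisenstein $p$ needs to be checked, and there Proposition \ref{reducible} applies. So \eqref{ratio} holds for every $E$ satisfying the hypotheses of the theorem.

The factor $s'_\kappa s_\kappa^{-1}$ is independent of $E$, so we may compute it on a single curve. Choose a prime $\ell\nmid 6pD_K$, split in $K$, such that $-\ell$ is not a square modulo $p$. By the Chinese remainder theorem there is a curve $E_0/\Q$ with good reduction at the primes dividing $D_K$, good ordinary reduction at $p$, and supersingular reduction at $\ell$. Frobenius at $\ell$ has the irreducible characteristic polynomial $X^2+\ell$ on $E_0[p]$. So $E_0[p]$ is irreducible over $G_K$.

For such a curve, the two parts of Conjecture \ref{conj} are equivalent (\cite[Proposition 9.18]{BSTW}; see \cite[Theorem 4.7]{YZ}). We have proved part (1) for $E_0$, so part (2) holds for $E_0$. Comparing \eqref{ratio} with \eqref{defGr} for $E_0$ gives $s'_\kappa s_\kappa^{-1}\Lambda^\ur=\mathcal K\Lambda^\ur$. Now \eqref{ratio} is part (2) for $E$. \qed

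\section{Applications}

\subsection{Twists of finite order}
\begin{proof}[Proof of Corollary \ref{twists}]
Let $\mathfrak x\subset\Lambda$ be the kernel of $\xi$. Since $V_pE$ is absolutely irreducible over $G_K$, the fibre of $C_0$ at $\mathfrak x$ has no $H^0$ or $H^3$. So $C_0\otimes\Lambda_{\mathfrak x}$ is given by a square matrix in degrees $1$ and $2$. By Lemma \ref{basic}(2) and Theorem \ref{main}, its determinant is a unit times $\CL_p^{\PR}(E/K)$. Hence $\CL_p^{\PR}(E/K)(\xi)\neq0$ if and only if the $H^1$ of the fibre vanishes.

The number $\alpha_p$ is not a root of unity. So this $H^1$ is $H^1_f(K,V_pE\otimes\xi)$, and the factors at $p$ in \eqref{interp} are nonzero. Finally, $L(E/K,\xi^{-1},1)$ is the complex conjugate of $L(E/K,\xi,1)$.
\end{proof}

\subsection{The anticyclotomic main conjecture}
Let $K_\infty^-$ be the anticyclotomic $\Z_p$-extension of $K$. Its Iwasawa algebra is $\Lambda^-=\Lambda/J$, where $J=(\gamma^+-1)$. Let $\CX_\Gr(E/K_\infty^-)$ and $\CL_p^{\mathrm{BDP}}(E/K)$ be as in \cite[\S\S2.1, 3.5]{YZ}. The next result removes the surjectivity hypothesis from the integral statement of \cite[Theorem 5.7(1)]{YZ}. At Eisenstein primes it recovers results of \cite{CGS,KY}.

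\begin{cor}\label{bdp}
Suppose that every prime dividing $N$ splits in $K$, and that $D_K$ is odd and different from $-3$. Then $\CX_\Gr(E/K_\infty^-)$ is $\Lambda^-$-torsion, and its characteristic ideal is generated by $\CL_p^{\mathrm{BDP}}(E/K)$ in $\Lambda^\ur/J$.
\end{cor}

\begin{proof}
The hypotheses of Theorem \ref{main} hold. The reduction of $\CL_p^{\Gr}(E/K)$ modulo $J$ is a unit times $\CL_p^{\mathrm{BDP}}(E/K)$, and it is nonzero \cite[Theorem 2.3.1, Proposition 2.4.5]{CGS}. So $C_\Gr$ is acyclic at $J$. The argument with determinants in Lemma \ref{descent} then shows that $H^2(C_\Gr\otimes\Lambda^-)$ is torsion, with characteristic ideal generated by $\CL_p^{\mathrm{BDP}}(E/K)$.

The primes dividing $N$ are split, so they are finitely decomposed in $K_\infty^-$. At the primes dividing $D_K$, the $G_K$-module $\bT$ is unramified. So \eqref{PT} holds over $\Lambda^-$. Its last term is finite, because $\fpb$ is infinitely ramified in $K_\infty^-$ and $E$ has good ordinary reduction at $p$. The corollary follows.
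\end{proof}

\end{document}
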